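\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\bbox}{\vrule height7pt width4pt depth1pt}
\newcommand{\body}{\operatorname{body}}

\def\F{{\cal F}}
\def\P{{\cal P}}
\def\B{{\cal B}}
\def\I{{\cal I}}
\def\Y{{\cal Y}}

\begin{document}
\title{Grids vs matchings among the edges of a topological graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $G$ be a graph on $n$ vertices drawn in the plane, and let $k$ be fixed.
We prove that either $G$ has $O(n)$ edges, or it contains $2k$ edges with
distinct endpoints such that each of the first $k$ crosses each of the last
$k$. This settles a conjecture of Ackerman, Fox, Pach and Suk, who obtained
the bound $O(n\log^* n)$. The proof finds a ``small'' edge, one that is
crossed by no large matching, following the method of Moran and Pinchasi for
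pseudo-discs. The same argument shows that a string graph with no induced
$K_{t,t}$ has a vertex whose neighborhood has bounded independence number.
\end{abstract}

\section{Introduction}

A \emph{topological graph} is a finite graph, without loops or multiple edges,
drawn in the plane with its vertices as distinct points and its edges as
Jordan arcs. An edge contains no vertex other than its endpoints. Two edges
have finitely many common points, each of which is a common endpoint or a
crossing. Edges may cross many times, even if they are adjacent. A
\emph{matching} is a set of edges no two of which share an endpoint. The edges
of a matching are allowed to cross.

A \emph{$k$-grid} consists of two sets of $k$ edges such that every edge of
the first set crosses every edge of the second. Pach, Pinchasi, Sharir and
T\'oth~\cite{PPST05} proved that $C_kn$ edges on $n$ vertices force a $k$-grid
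in which one of the two sets is a star. Tardos and T\'oth~\cite{TT07} showed
that both sets can be required to be stars. At the other extreme, a $k$-grid
has \emph{distinct vertices} if its $2k$ edges form a matching. Ackerman, Fox,
Pach and Suk~\cite{AFPS14} conjectured in 2009 that a linear number of edges
forces such a grid too. They verified special cases and proved the general
bound $O_k(n\log^* n)$, which to our knowledge has not been improved since.

We prove this conjecture. A natural plan is to remove, one at a time, edges
that are involved in few crossings. If the graph is itself a matching and has
no $k$-grid, such an edge exists by a theorem of Fox and Pach~\cite{FP10}. In
general it does not. Two large stars can cross each other completely, and this
drawing has no $2$-grid with distinct vertices.

The right notion of a small edge comes from the work of Moran and
Pinchasi~\cite{MP15}, which extends that of Pinchasi~\cite{P14}. They consider
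hyper-graphs defined by pseudo-discs, or by half-spaces in $\mathbb{R}^3$, and
find a hyper-edge that meets at most $156$ pairwise disjoint hyper-edges.
Their idea is to look for it inside a maximum matching. An exchange argument,
a planarity lemma and random sampling show that an average member of this
matching is small. Small members are then removed repeatedly.

We follow this outline. The planarity lemma is false for arbitrary curves,
which can join all pairs of members of a matching, and our main work is to
replace it. The replacement is a theorem on fans of paths. To prove it we
shorten all the paths simultaneously, with lengths given by Brouwer's fixed
point theorem. Cutting edges after a prescribed number of crossings is an idea
from~\cite{PPST05,TT07}, and the equilibrium we use resembles the fractional
stable matchings of Aharoni and Fleiner~\cite{AF03}.

\section{Our results}

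A \emph{connected set} in a finite graph $\Gamma$ is a non-empty set of
vertices that induces a connected subgraph. Families of sets are finite and
indexed, so different members may be equal as sets. Two families are
\emph{$t$-entangled} if one can choose $t$ members of the first and $t$
members of the second so that each of the former intersects each of the
latter. The two families may coincide, and a member may be chosen on both
sides. Throughout, $h\geq 3$ and $t\geq 2$ are integers.

\subsection{The case of topological graphs}

\begin{theorem}\label{theorem:main}
For every $k\geq 1$ there is a constant $C_k$ such that a topological graph on
$n$ vertices that has no $k$-grid with distinct vertices has at most $C_kn$
edges.
\end{theorem}

We derive Theorem~\ref{theorem:main} from the existence of a small edge.

\begin{theorem}\label{theorem:edge}
For every $k\geq 1$ there is a constant $c_k$ with the following property. Let
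$G$ be a topological graph with at least one edge and no $k$-grid with
distinct vertices. Then $G$ has an edge $e$ such that every matching formed by
edges crossing $e$ has size at most $c_k$.
\end{theorem}

Removing small edges one by one, we get an ordering in which the later edges
crossing any given edge are covered by $2c_k$ vertices. A random set of
vertices then retains a constant fraction of the edges with no crossing
between independent ones, and the linear bound follows. The details are in
Section~\ref{sec:topological}. We make no attempt to optimize the constants.

\subsection{The case of connected sets}

\begin{theorem}\label{theorem:sets}
For all $h$ and $t$ there is a constant $c$ with the following property. Let
$\F$ be a non-empty family of connected sets in a graph with no $K_h$ minor.
If the intersection graph of $\F$ has no induced $K_{t,t}$, then some member
of $\F$ intersects at most $c$ pairwise disjoint members of $\F$.
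\end{theorem}

String graphs are exactly the intersection graphs of connected sets in planar
graphs (see~\cite{L17}), so they are covered by the case $h=5$. Intersection
graphs of pseudo-discs have no induced $K_{3,3}$ (see~\cite{CH12,MP15}).
Theorem~\ref{theorem:sets} shows that, among string graphs, this fact alone
accounts for the small pseudo-disc of~\cite{P14}, apart from the value of the
constant. In contrast with the theorem of Fox and Pach~\cite{FP10}, where
$K_{t,t}$ is forbidden as a subgraph, arbitrarily large cliques are allowed.

The \emph{inductive independence number}, or \emph{$\alpha$-degeneracy}, of a
graph is the least $c$ such that every non-empty induced subgraph has a vertex
with no $c+1$ pairwise non-adjacent neighbors; see~\cite{YB12}, and
\cite{B26} for recent bounds in other classes without induced bicliques. For
$K_{t,t}$ it equals $t$. Hence a hereditary class of string graphs has bounded
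inductive independence number if and only if it omits some $K_{t,t}$. The
assumption on minors cannot be dropped, because every graph is an intersection
graph of connected sets, and there are graphs of large girth and large minimum
degree.

Theorems~\ref{theorem:edge} and~\ref{theorem:sets} both follow from the next
statement, in which $\B$ plays the role of the maximum matching.

\begin{theorem}\label{theorem:general}
For all $h$ and $t$ there is a constant $c=c(h,t)$ with the following
property. Let $n\geq 1$, and let $\B=\{B_1,\ldots,B_n\}$ and
$\I_1,\ldots,\I_n$ be families of connected sets in a graph with no $K_h$
minor. Suppose that:
\begin{enumerate}
\item no two of these $n+1$ families, equal or not, are $t$-entangled;
\item for every $i$ there is an injection $\varphi_i:\I_i\to\{1,\ldots,n\}$
such that each $x\in\I_i$ intersects both $B_i$ and $B_{\varphi_i(x)}$.
\end{enumerate}
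Then $|\I_i|\leq c$ for some $i$.
\end{theorem}

Section~\ref{sec:sets} contains the proofs of Theorems~\ref{theorem:sets}
and~\ref{theorem:general}.

\subsection{The case of fans}

Fix a set $U$ of vertices of a graph, called \emph{terminals}. An
\emph{$m$-fan} at $w\in U$ is a family of $m$ paths from $w$ to $m$ distinct
other terminals, with no terminal as an inner vertex. The paths of a fan may
intersect each other. The \emph{interior} of a path is the set of its inner
vertices.

\begin{theorem}\label{theorem:fans}
For all $h$, $t$ and $\beta>0$ there is an integer $m\geq1$ with the following
property. Let $\Gamma$ be a graph with no $K_h$ minor and with a non-empty set
$U$ of terminals. Let $W\subseteq U$ satisfy $|W|\geq\beta|U|$, and let $\P_w$
be an $m$-fan at $w$ for every $w\in W$. Then there are $w,w'\in W$, possibly
equal, such that the interiors of the paths of $\P_w$ and those of $\P_{w'}$
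form $t$-entangled families.
\end{theorem}

This is our substitute for the planarity lemma of~\cite{MP15}. It is proved in
Section~\ref{sec:fans}.

\subsection{Connection to natural grids}

A grid with distinct vertices is \emph{natural} if the edges within each of
its two sets do not cross. A second conjecture in~\cite{AFPS14} is that a
straight-line drawing with no natural $k$-grid has $O_k(n)$ edges. By
Theorem~\ref{theorem:sets}, such a drawing has an edge that meets only
$O_k(1)$ pairwise disjoint edges. We do not know how to deduce a linear bound
from this, and we do not settle the second conjecture.

\subsection{An algorithmic application}

Suppose that the vertices of a graph are ordered so that no vertex has $c+1$
pairwise non-adjacent later neighbors. Then a maximum weight independent set
can be approximated within a factor of $c$ in polynomial
time~\cite{AADK02,YB12}. For fixed $c$ such an ordering, when it exists, is
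found in polynomial time by repeatedly removing a small vertex.
Theorem~\ref{theorem:sets} therefore gives, for every fixed $t$, a constant
factor approximation for string graphs with no induced $K_{t,t}$. The
algorithm does not need a representation by curves.

\section{The case of fans}
\label{sec:fans}

We need two lemmas before proving Theorem~\ref{theorem:fans}. The first is a
standard way to recognize a clique minor (compare~\cite{L17}).

\begin{lemma}\label{lemma:minor}
Let $X_1,\ldots,X_h$ be pairwise disjoint connected sets in $\Gamma$. Let
$Y_{ij}$, for $1\leq i<j\leq h$, be pairwise disjoint connected sets such that
$Y_{ij}$ intersects $X_i$ and $X_j$ and no other $X_l$. Then $\Gamma$ has a
$K_h$ minor.
\end{lemma}

\noindent {\bf Proof.}
Inside each $Y_{ij}$ take a shortest path from $X_i$ to $X_j$. The interiors
of these paths are pairwise disjoint and avoid every $X_l$. Contract each
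$X_l$ to a vertex and each path to an edge.
\bbox

\bigskip

The second lemma is a sampling argument in the style of Clarkson and
Shor~\cite{CS89}. Closely related arguments appear in~\cite{MP15,HKW25}, and
the passage to a minor is similar to one in~\cite{KL24}. We use Mader's
theorem~\cite{M67}: for every graph $H$ there is a constant $a$ such that a
graph on $n$ vertices with no subdivision of $H$ has at most $an$ edges. Two
edges are \emph{independent} if they have no common end.

\begin{lemma}\label{lemma:sample}
For all $h$ and $b$ there is a constant $D=D(h,b)\geq 1$ with the following
property. Let $\Gamma$ have no $K_h$ minor, and let $A$ be a graph with
$V(A)\subseteq V(\Gamma)$. For every edge $e$ of $A$, let $Q_e$ be a connected
set in $\Gamma$ containing both ends of $e$, and let $Z_e$ be a set of at most
$b$ vertices of $A$ containing neither end of $e$. Suppose that whenever $e$
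and $f$ are independent and $Q_e\cap Q_f\neq\emptyset$, an end of $f$ lies in
$Z_e$ or an end of $e$ lies in $Z_f$. Then $|E(A)|\leq D|V(A)|$.
\end{lemma}

\noindent {\bf Proof.}
Select the vertices of $A$ independently, each with probability $\frac12$.
Retain an edge $e$ if both its ends are selected and no vertex of $Z_e$ is.
For some outcome the graph $A'$ of retained edges has at least
$2^{-b-2}|E(A)|$ edges. Any two independent edges $e,f$ of $A'$ satisfy
$Q_e\cap Q_f=\emptyset$.

Let $H$ be $K_h$ with every edge subdivided twice, and suppose that $A'$
contains a subdivision of $H$. It consists of $h$ branch vertices joined by
internally disjoint paths, each with at least three edges. Let $X_i$ be the
union of the sets $Q_e$ over the edges of the subdivision at the $i$th branch
vertex. Let $Y_{ij}$ be the union of the sets $Q_e$ over the edges of the path
between the $i$th and $j$th branch vertices, except its first and last edge.
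These sets satisfy the conditions of Lemma~\ref{lemma:minor}, which is
impossible. By Mader's theorem $|E(A')|\leq a|V(A)|$, with $a\geq1$ depending
only on $h$. Take $D=2^{b+2}a$.
\bbox

\bigskip

\noindent {\bf Proof of Theorem~\ref{theorem:fans}.}
By Ramsey's theorem there is an integer $s$ such that every coloring of the
pairs of an $s$-element set with $(h+1)^2+1$ colors has a monochromatic subset
of size $2t+h$. Put
$$
\Delta=\left\lceil \frac{2D(h,4h+2)}{\beta}\right\rceil,\qquad
N=7hs\Delta^{h+1},\qquad
\theta=2\Delta t(2N)^t,\qquad
m=N\theta.
$$
Suppose that the conclusion fails for this $m$. Paths from different fans are
regarded as different objects.

We begin by shortening the paths. Informally, a path stops once it has met
$\theta$ shortened paths of a single other fan, or shortened paths of $h$
different other fans. This rule is circular, so we allow the last vertex of a
path to be present fractionally and look for a fixed point.

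Let $y\in\P_w$ have inner vertices $v_1,\ldots,v_{\ell(y)}$, listed from $w$.
Given a real number $q_y\in[0,\ell(y)]$, put
$$
a_y(v_j)=\min\{1,\max\{0,q_y-j+1\}\},
$$
and put $a_y(v)=0$ for all other vertices $v$. The \emph{body} of $y$ is the
set $\body(y)=\{v: a_y(v)=1\}$, an initial segment of its interior. There is
at most one vertex with $0<a_y(v)<1$. If it exists we call it the \emph{tip}
of $y$. It is the first vertex of $y$ outside $\{w\}\cup\body(y)$.

For paths $y,z$ and a terminal $u\in W$ define
$$
\kappa(y,z)=\max_{v}\,\min\{a_y(v),a_z(v)\},\qquad
\kappa(y,u)=\sum_{z\in\P_u}\kappa(y,z).
$$
Thus $\kappa(y,z)=\kappa(z,y)\in[0,1]$. This number equals $1$ if the two
bodies intersect, and it is positive only if the two interiors intersect. The
\emph{load} of $y\in\P_w$ is
$$
L(y)=\max\Bigl\{\frac1\theta\max_{u}\kappa(y,u),\ \
\frac1h\sum_{u}\min\{1,\kappa(y,u)\}\Bigr\},
$$
where $u$ ranges over $W\setminus\{w\}$ and an empty maximum is $0$.

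\begin{claim}\label{claim:fixed}
The numbers $q_y$ can be chosen so that $L(y)\leq 1$ for every path $y$, with
equality whenever $q_y<\ell(y)$.
\end{claim}

\noindent {\bf Proof.}
Each load is a continuous function of the vector $q=(q_y)$. Replacing every
coordinate $q_y$ by the point of $[0,\ell(y)]$ nearest to $q_y+1-L(y)$
therefore defines a continuous map of the box $\prod_y[0,\ell(y)]$ to itself.
By Brouwer's theorem it has a fixed point. At this point, $L(y)<1$ forces
$q_y=\ell(y)$. Also $L(y)>1$ forces $q_y=0$, which is impossible because
$q_y=0$ gives $L(y)=0$.
\bbox

\bigskip

Fix such a choice. For $y\in\P_w$, the body of $y$ intersects bodies from at
most $h$ fans other than $\P_w$. In particular, every vertex lies in bodies
from at most $h+1$ fans.

For a vertex $v$, consider the terminals whose fans contain a path with tip
$v$. If there are at most $h$ of them, let $O(v)$ be the set of all of them.
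Otherwise call $v$ \emph{crowded}, and let $O(v)$ consist of any $h+1$ of
them.

Define a graph $A$ on $U$. Distinct terminals $w$ and $u$ are adjacent in $A$
if $\Gamma$ has a connected set of the form
\begin{equation}\label{eq:witness}
\{w,u\}\cup\body(y)\cup\body(z)\cup\{v\},
\end{equation}
where $y\in\P_w$, $z\in\P_u$, and $O(v)$ contains $w$ or $u$. Any of the last
three terms may be omitted.

\begin{claim}\label{claim:sparse}
Some $w\in W$ has at most $\Delta$ neighbors in $A$.
\end{claim}

\noindent {\bf Proof.}
For every edge $e=wu$ of $A$ fix a set $Q_e$ as in (\ref{eq:witness}). It
contains no terminal except $w$ and $u$. Let $Z_e$ consist of the terminals,
other than $w$ and $u$, that belong to $O(v)$ or whose fans have a body
intersecting $Q_e$. The two bodies in (\ref{eq:witness}) contribute at most
$h$ terminals each, and $v$ contributes at most $2(h+1)$. Hence
$|Z_e|\leq 4h+2$.

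Let $e$ and $f$ be independent edges, and suppose that $Q_e$ and $Q_f$ have a
common vertex. This vertex is not a terminal. If it lies in one of the bodies
forming $Q_f$, then an end of $f$ is in $Z_e$. The same holds with $e$ and $f$
exchanged. In the remaining case it is the extra vertex $v$ of both sets, and
then $O(v)$ contains an end of $f$, which again lies in $Z_e$. By
Lemma~\ref{lemma:sample} the degrees in $A$ add up to at most
$2D(h,4h+2)|U|\leq\Delta|W|$.
\bbox

\bigskip

Fix $w$ as in Claim~\ref{claim:sparse}. Call $y\in\P_w$ \emph{jammed} if it
has a crowded tip. We observe that, for $u\in W\setminus\{w\}$,
\begin{equation}\label{eq:neighbor}
\mbox{if $y$ is not jammed and $\kappa(y,u)>0$, then $u$ is a neighbor of $w$
in $A$.}
\end{equation}
To see this, take $z\in\P_u$ and a vertex $v$ with $a_y(v)>0$ and $a_z(v)>0$.
If $v$ lies in one of the two bodies, then $\{w,u\}\cup\body(y)\cup\body(z)$
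is connected. Otherwise $v$ is the tip of both paths. Then $w\in O(v)$,
because $v$ is not crowded, and the set (\ref{eq:witness}) is connected.

We now discard two kinds of paths from $\P_w$.

First, discard every $y$ with $q_y=\ell(y)$. The far end of such a path is a
neighbor of $w$ in $A$. These ends are distinct, so at most $\Delta$ paths are
discarded.

Second, discard every $y$ that is not jammed and has $\kappa(y,u)=\theta$ for
some $u\neq w$. By (\ref{eq:neighbor}) there are at most $\Delta$ choices of
$u$. Fix one. The interior of each such $y$ intersects the interiors of at
least $\theta$ paths of $\P_u$. On the other hand, for any $t$ paths of
$\P_u$, fewer than $t$ interiors from $\P_w$ intersect all their interiors.
Since $\theta\geq 2t$, the number of paths discarded because of $u$ is at most
$$
t\binom{m}{t}\Big/\binom{\theta}{t}\leq t\Bigl(\frac{2m}{\theta}\Bigr)^t
=t(2N)^t.
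$$
In total we discard at most $\Delta+\Delta t(2N)^t\leq\theta\leq m/2$ paths.

For $y\in\P_w$ and a path $z$ of another fan, put $\mu(y,z)=\kappa(y,z)+1$ if
$y$ and $z$ have a common tip, and $\mu(y,z)=\kappa(y,z)$ otherwise. If
$\mu(y,z)>0$, then the interiors of $y$ and $z$ intersect. No vertex lies in
$t$ interiors from $\P_w$, since these interiors are not $t$-entangled with
themselves. Together with $L(z)\leq 1$ this gives
\begin{equation}\label{eq:capacity}
\sum_{y\in\P_w}\mu(y,z)\leq\kappa(z,w)+t\leq 2\theta.
\end{equation}

\begin{claim}\label{claim:spread}
For every remaining $y\in\P_w$ there are $h$ terminals $u\in W$, all of them
neighbors of $w$ in $A$, such that $\sum_{z\in\P_u}\mu(y,z)\geq 1/\Delta$.
\end{claim}

\noindent {\bf Proof.}
Suppose that $y$ is jammed, with tip $v$. There are at least $h$ terminals
$u\in O(v)\setminus\{w\}$. Each has a path $z\in\P_u$ with tip $v$. Then
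$\mu(y,z)\geq 1$, and (\ref{eq:witness}) shows that $u$ is a neighbor of $w$.

Suppose that $y$ is not jammed. As it was not discarded,
Claim~\ref{claim:fixed} gives $\sum_{u\neq w}\min\{1,\kappa(y,u)\}=h$. By
(\ref{eq:neighbor}), only neighbors of $w$ contribute to this sum. The terms
smaller than $1/\Delta$ therefore add up to less than $1$. Every term is at
most $1$, so at least $h$ terms are at least $1/\Delta$.
\bbox

\bigskip

There are at most $\Delta^h$ sets of $h$ neighbors of $w$. Hence the same
terminals $u_1,\ldots,u_h$ satisfy Claim~\ref{claim:spread} for all paths in
some family $\Y\subseteq\P_w$ with
$$
|\Y|\geq\frac{m}{2\Delta^h}>3hs\Delta\theta.
$$

We choose, one after another, $s$ tuples $(z^r_0,z^r_1,\ldots,z^r_h)$, for
$1\leq r\leq s$, with no path used twice, such that
$$
z^r_0\in\Y,\qquad z^r_j\in\P_{u_j},\qquad \mu(z^r_0,z^r_j)>0
\qquad(1\leq j\leq h).
$$
Suppose that fewer than $s$ tuples have been chosen. An unused $y\in\Y$ can
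start a new tuple unless, for some $j$, every $z\in\P_{u_j}$ with $\mu(y,z)>0$
is already used. In that case the sum of $\mu(y,z)$ over the used paths
$z\in\P_{u_j}$ is at least $1/\Delta$. By (\ref{eq:capacity}), for each $j$
this happens for at most $2s\Delta\theta$ paths $y$. So at most
$s+2hs\Delta\theta<|\Y|$ members of $\Y$ are unavailable, and we can continue.

Let $Y_r$ be the union of the full interiors of the paths in the $r$th tuple.
It is a connected set, it contains no terminal, and each of $u_1,\ldots,u_h$
is adjacent in $\Gamma$ to one of its vertices. Color a pair $r<r'$ white if
$Y_r\cap Y_{r'}=\emptyset$. Otherwise color it by a pair $(j,j')$ such that
the interiors of $z^r_j$ and $z^{r'}_{j'}$ intersect. There is a monochromatic
set of $2t+h$ indices.

If its color is $(j,j')$, take the paths $z^r_j$ for its first $t$ indices and
the paths $z^{r'}_{j'}$ for its last $t$ indices. Their interiors show that
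two fans, possibly equal, are $t$-entangled, contrary to our assumption. If
its color is white, then $h$ pairwise disjoint sets $Y_r$ together with
$u_1,\ldots,u_h$ give a $K_{h,h}$ minor in $\Gamma$. Contracting a perfect
matching of $K_{h,h}$ gives a $K_h$ minor, which is again a contradiction.
\bbox

\section{The case of connected sets}
\label{sec:sets}

We first deduce Theorem~\ref{theorem:general} from Theorem~\ref{theorem:fans},
and then obtain Theorem~\ref{theorem:sets} by an exchange argument.

The members of $\B$ may intersect one another. To deal with this we use a
theorem of K\"uhn and Osthus~\cite{KO04}: for every graph $H$ and every $t$
there is $d$ such that every graph of average degree at least $d$ contains
$K_{t,t}$ as a subgraph or a subdivision of $H$ as an induced subgraph. The
following consequence is known, see also~\cite{FP10,L17}.

\begin{lemma}\label{lemma:orient}
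For all $h$ and $t$ there is an integer $d\geq1$ with the following property.
Let $\B$ be a family of connected sets in a graph with no $K_h$ minor. If $\B$
is not $t$-entangled with itself, then its intersection graph has an
orientation with all out-degrees at most $d$.
\end{lemma}

\noindent {\bf Proof.}
The intersection graph has no $K_{t,t}$ subgraph. Let $H$ be $K_h$ with every
edge subdivided once. An induced subdivision of $H$ would contradict
Lemma~\ref{lemma:minor}: take for $X_i$ the sets at the branch vertices, and
for $Y_{ij}$ the union of the sets at the inner vertices of the corresponding
path. Hence every non-empty induced subgraph has a vertex of degree at most
$d$, for a suitable $d$. Remove such vertices one at a time, directing their
remaining edges away from them.
\bbox

\bigskip

\noindent {\bf Proof of Theorem~\ref{theorem:general}.}
Let $\Gamma$ be the underlying graph. Take $d$ and an orientation of the
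intersection graph of $\B$ from Lemma~\ref{lemma:orient}, and put
$p=2^{-(2d+t+2)}$. Let $m$ be given by Theorem~\ref{theorem:fans} for
$\beta=p/4$, and put
$$
r=4m/p,\qquad R=r+4d,\qquad c=tR^{t+1}.
$$
Suppose that $|\I_i|>c$ for every $i$.

Fix $i$, and remove from $\I_i$ the member $x$ with $\varphi_i(x)=i$, if there
is one. At least $c$ members remain. Inside each of them, say $x$, choose a
path $P_{i,x}$ from $B_i$ to $B_{\varphi_i(x)}$. List the indices $j\neq i$
for which $B_j$ intersects $P_{i,x}$, in the order in which the path first
reaches these sets, breaking ties by the value of $j$. We call this list the
\emph{word} of $x$. Its letters are distinct, and one of them is
$\varphi_i(x)$.

\begin{claim}\label{claim:word}
There is a word $\pi_i$ of length less than $t$, possibly empty, and there are
$R$ members of $\I_i$ whose words begin with $\pi_i$ and continue with $R$
distinct letters.
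\end{claim}

\noindent {\bf Proof.}
Otherwise the words have at most $1+R+\cdots+R^t<R^{t+1}$ different prefixes
of length at most $t$. Assign to each member the first $t$ letters of its
word, or the entire word if it is shorter. A prefix of length $t$ is assigned
to fewer than $t$ members, because $\I_i$ and $\B$ are not $t$-entangled. A
shorter one is also assigned to fewer than $t$ members, because it contains
$\varphi_i(x)$ for each of them and $\varphi_i$ is injective. So there are
fewer than $tR^{t+1}=c$ members, a contradiction.
\bbox

\bigskip

For each of these $R$ members $x$, let $j(i,x)$ be the letter following
$\pi_i$. The intersection graph of $\B$ has at most $dn$ edges. Therefore, for
at least $n/2$ indices $i$, the set $B_i$ intersects at most $4d$ other
members of $\B$. For each such $i$, choose $r$ of the $R$ members so that
$B_{j(i,x)}$ is disjoint from $B_i$. This gives at least $nr/2$ pairs $(i,x)$.

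Select the indices $1,\ldots,n$ independently, each with probability
$\frac12$. An index \emph{survives} if it is selected and none of its
out-neighbors is. The sets $B_j$ with surviving indices are pairwise disjoint.
A pair $(i,x)$ is \emph{successful} if $i$ and $j(i,x)$ survive and no letter
of $\pi_i$ is selected. This requires two given indices to be selected and at
most $2d+t$ indices, all different from these two, not to be selected. So it
has probability at least $p$.

Fix an outcome with at least $pnr/2=2mn$ successful pairs. Let $W$ be the set
of indices $i$ that are the first coordinate of at least $m$ of them. The
other indices account for at most $mn$ successful pairs, and each index
accounts for at most $r$. Hence $|W|\geq mn/r=\beta n$.

Contract every surviving set $B_j$ to a single vertex, and let these vertices
be the terminals. The new graph has no $K_h$ minor and has at most $n$
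terminals. For a successful pair $(i,x)$, consider the part of $P_{i,x}$ that
ends at its first vertex in $B_{j(i,x)}$ and starts at the last preceding
vertex in $B_i$. If an inner vertex of this part lies in some $B_l$, then $l$
is a letter of $\pi_i$, and so $l$ does not survive. This part therefore
becomes a path between two terminals, with no terminal inside, whose interior
is contained in $x$.

For a fixed $i$ the indices $j(i,x)$ are distinct. We thus obtain an $m$-fan
at the terminal of each $i\in W$, whose paths come from distinct members of
$\I_i$. By Theorem~\ref{theorem:fans}, the interiors in two of these fans,
possibly equal, are $t$-entangled. Then so are the corresponding families
$\I_i$ and $\I_{i'}$, contrary to the first assumption of the theorem.
\bbox

\bigskip

\noindent {\bf Proof of Theorem~\ref{theorem:sets}.}
Let $c=c(h,t)$, and let $\B=\{B_1,\ldots,B_n\}$ be a largest family of
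pairwise disjoint members of $\F$. Suppose that for every $i$ there is a
family $\I_i$ of $c+1$ pairwise disjoint members of $\F$, all intersecting
$B_i$. We check the two assumptions of Theorem~\ref{theorem:general}, which
then gives a contradiction.

Suppose that two families of pairwise disjoint members of $\F$ are
$t$-entangled. Since $t\geq2$, no member can be chosen on both sides. The $2t$
chosen members therefore induce a $K_{t,t}$, which is excluded.

Next, any subfamily $J\subseteq\I_i$ intersects at least $|J|$ members of
$\B$. Otherwise we could replace those members by $J$ and get a larger family
of pairwise disjoint sets. Hall's theorem now provides the injection
$\varphi_i$.
\bbox

\section{The case of topological graphs}
\label{sec:topological}

It remains to prove Theorems~\ref{theorem:main} and~\ref{theorem:edge}. Given
a topological graph $G$, place a new vertex at every crossing point, and let
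$\Gamma$ be the resulting planar graph. It has no $K_5$ minor. For an edge $e$
of $G$, let $Q_e$ be the set of vertices of $\Gamma$ on $e$, including its
endpoints. This is a connected set. For distinct edges $e$ and $f$, the sets
$Q_e$ and $Q_f$ intersect exactly when $e$ and $f$ cross or share an endpoint.

\bigskip

\noindent {\bf Proof of Theorem~\ref{theorem:edge}.}
Put $c_k=c(5,3k)$. Let $\{e_1,\ldots,e_n\}$ be a maximum matching of $G$, and
suppose that each $e_i$ is crossed by all edges of a matching $M_i$ of size
$c_k+1$. We obtain a contradiction by applying Theorem~\ref{theorem:general}
with $t=3k$, $B_i=Q_{e_i}$ and $\I_i=\{Q_f: f\in M_i\}$.

For the first assumption, suppose that the families of two matchings are
$3k$-entangled. Take $k$ of the chosen edges on the first side. Their $2k$
endpoints are incident to at most $2k$ of the $3k$ chosen edges on the second
side. Hence $k$ edges on the second side share no endpoint with them, and so
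cross all of them. This is a $k$-grid with distinct vertices, which is
excluded.

For the second assumption, let $J\subseteq M_i$. At least $|J|$ of the edges
$e_1,\ldots,e_n$ have an endpoint on an edge of $J$, since otherwise replacing
them by $J$ would give a larger matching. By Hall's theorem the injection
$\varphi_i$ exists.
\bbox

\bigskip

\noindent {\bf Proof of Theorem~\ref{theorem:main}.}
Deleting edges creates no grid. We may therefore order the edges of $G$ by
repeatedly removing an edge given by Theorem~\ref{theorem:edge}. For an edge
$e$, consider the later edges that cross $e$ and are independent of it. Let
$Z_e$ be the set of endpoints of a maximal matching among them. Then
$|Z_e|\leq 2c_k$, the set $Z_e$ contains no endpoint of $e$, and each of these
later edges has an endpoint in $Z_e$.

If $e$ and $f$ are independent and $Q_e\cap Q_f\neq\emptyset$, then they
cross. Assuming that $f$ is the later one, it has an endpoint in $Z_e$.
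Lemma~\ref{lemma:sample}, applied with $A=G$, gives
$|E(G)|\leq D(5,2c_k)\,|V(G)|$.
\bbox

\bigskip

\noindent {\bf Remark.}
The plane was used only to ensure that $\Gamma$ excludes a fixed clique minor.
Theorems~\ref{theorem:main} and~\ref{theorem:edge} therefore hold for drawings
on any fixed compact surface, with constants depending also on the surface.

\end{document}
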